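\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}

\newtheorem{thm}{Theorem}[section]
\newtheorem{cor}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\numberwithin{equation}{section}
\renewcommand{\labelenumi}{(\roman{enumi})}

\let\eps=\varepsilon
\def\svec{\boldsymbol{s}}
\def\tvec{\boldsymbol{t}}
\def\one{\boldsymbol{1}}
\def\B{\mathcal{B}}
\def\D{\mathcal{D}}
\def\En{\mathcal{E}}
\def\Eend{\mathcal{E}_{\mathrm{end}}}
\def\F{\mathcal{F}}
\def\G{\mathcal{G}}
\def\T{^{\mathsf{T}}}
\def\E{\operatorname{\mathbb{E}}}
\def\Prob{\operatorname{Prob}}
\def\Var{\operatorname{Var}}
\def\Cov{\operatorname{Cov}}
\def\logit{\operatorname{logit}}
\def\abs#1{\lvert#1\rvert}
\def\norm#1{\lVert#1\rVert}

\begin{document}

\title{Effective resistance and random bipartite graphs and digraphs
with specified degrees and arbitrary forbidden edges}
\author{Claude}
\date{Autonomous unpublished manuscript}
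\maketitle

\begin{abstract}
Let $G$ be a uniformly random spanning subgraph, with specified degrees,
of an arbitrary bipartite graph on $n$ vertices. Give each edge a
conductance equal to the variance of its indicator, and let $R$ be the
largest effective resistance between two vertices. We show that this
network controls the dependence between the edges of $G$ as soon as
$R\log n$ is small. The variance of every linear function of the edges is
given by a Dirichlet principle, with relative error $O(R\log n)$. The
effect on the number of graphs of changing the degrees of two vertices,
however distant, is measured by the resistance between them. Also, $G$ can
be sandwiched between two graphs with independent edges, with relative
error $O(\sqrt{R\log n}\,)$ in the edge probabilities, which is best
possible. No density, regularity or expansion is assumed, so the results
cover hosts such as thickened lattices. They also hold for digraphs and
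for orientations with specified degrees. The proof eliminates the vertices
of the difference of two independent samples in random order.
\end{abstract}

\section{Introduction}\label{s:intro}

Let $\svec$ and $\tvec$ be degree sequences for the two parts of a vertex
set $V$ of size $n$, and let $H$ be a set of forbidden edges between the
parts. Write $\B(\svec,\tvec,H)$ for the set of simple bipartite graphs
that have these degrees and avoid $H$. Its members can be viewed as 0-1
matrices with given line sums and with zeros in prescribed positions. The
permitted edges form the \emph{host graph} $\Gamma=(V,E)$. Let $G$ be a
uniformly random member of $\B(\svec,\tvec,H)$, which we assume is not
empty, and let $p_e$ be the probability that $G$ contains the edge $e$.

The basic question about $G$ is how far its edges are from being
independent. Greenhill and McKay~\cite{GM} answered it for dense, nearly
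semiregular degrees and sparse $H$. Here we treat arbitrary $\svec$,
$\tvec$ and $H$ under one hypothesis. Regard $\Gamma$ as an electrical
network in which $e$ has conductance $p_e(1-p_e)$. We require only that
all effective resistances are small compared to $1/\log n$.

Under this hypothesis the covariance matrix of the edges is asymptotic, in
every direction, to that of independent Gaussian variables conditioned on
the line sums. Linear statistics satisfy a central limit theorem, and $G$
agrees with a graph having independent edges outside a sparse independent
set of exceptions. The exact statements are in Theorem~\ref{main} and its
corollaries. For the last conclusion the threshold $1/\log n$ cannot be
improved, even if $H$ is empty.

\medskip

We next describe earlier work. Asymptotic enumeration of
$\B(\svec,\tvec,H)$, and hence subgraph probabilities, was achieved in the
sparse range by McKay~\cite{McKay} and by Greenhill, Hasheminezhad, Iliffe
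and McKay~\cite{GHIM}, and in the dense range in~\cite{CGM,GM}. Liebenau
and Wormald~\cite{LW} covered intermediate densities when $H$ is empty or
a matching. Barvinok~\cite{Barv} and Barvinok and Hartigan~\cite{BH}
handled irregular dense degrees by means of the maximum entropy matrix.
For hosts far from complete, Isaev and McKay~\cite{IM} counted factors of
dense non-bipartite graphs, and Isaev, McKay and Zhang~\cite{IMZ} counted
Eulerian orientations, in both cases assuming strong expansion.

Comparison with independent edges by a coupling was proposed for regular
graphs by Kim and Vu~\cite{KV}. After work of Gao, Isaev and
McKay~\cite{GIM,GIM2}, their sandwich conjecture was proved by Behague,
Il'kovi\v{c} and Montgomery~\cite{BIM}. Klimo\v{s}ov\'a, Reiher,
Ruci\'nski and \v{S}ileikis~\cite{KRRS} obtained a sandwich for
sufficiently dense semiregular bipartite graphs. Gao and
Ohapkin~\cite{GO} obtained the lower half for a class of sparse irregular
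graphs, and asked whether such an embedding can be found without knowing
the asymptotic edge probabilities. Theorem~\ref{main}(iii) does this, on
both sides, for bipartite graphs.

The asymptotic formulae and couplings just listed concern hosts that are
nearly complete or expand well. For lattices, Gaussian fluctuations and
long-range order have been proved using special structure, such as
planarity~\cite{Kenyon} or reflection positivity~\cite{Taggi}. We know of
no previous result of either kind for general hosts. On the other hand,
those two papers treat bounded degrees, which our hypothesis excludes. We
also do not treat factors of non-bipartite graphs, and we estimate ratios
of the numbers $\abs{\B(\svec,\tvec,H)}$ rather than the numbers
themselves.

\medskip

Section~\ref{s:graphs} states the main theorem and draws consequences for
bipartite graphs. Section~\ref{s:digraphs} deals with digraphs and
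orientations. The main theorem is proved in Section~\ref{s:proof}.

The letters $c$ and $C$ denote positive absolute constants, respectively
small and large, which may differ between statements. Constants implied by
$O(\,)$ are absolute. We write $\logit p=\log(p/(1-p))$.

\section{Subgraphs of random bipartite graphs}\label{s:graphs}

Let $e^-$ and $e^+$ be the ends of $e\in E$ in the first and second parts.
For $g\in\mathbb{R}^V$ and $\omega\in\mathbb{R}^E$ define
\[
 (\nabla g)_e=g(e^+)-g(e^-),\qquad
 \partial\omega=\sum_{e\in E}\omega_e(\one_{e^+}-\one_{e^-}).
\]
Then $\B(\svec,\tvec,H)$ is the set of $\omega\in\{0,1\}^E$ with
$\partial\omega=b$, where $b=(-\svec,\tvec)$.

It is useful to allow arbitrary edge weights $w_e>0$. The weight of
$\omega$ is $\prod_e w_e^{\omega_e}$, and $Z(b')$ is the total weight of
all $\omega\in\{0,1\}^E$ with $\partial\omega=b'$. Choose $G$ from
$\B(\svec,\tvec,H)$ with probability proportional to its weight, let $X$
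be its indicator vector, and put
\[
 p_e=\E X_e,\qquad v_e=p_e(1-p_e),\qquad \Sigma_{ef}=\Cov(X_e,X_f).
\]
For $a\in\mathbb{R}^E$ and distinct vertices $x,y$, define
\begin{gather*}
 \norm{a}^2=\sum_e v_ea_e^2,\qquad \En(a)=\min_g\,\norm{a+\nabla g}^2,\\
 1/R_{xy}=\min\bigl\{\norm{\nabla g}^2 : g(x)=0,\ g(y)=1\bigr\},
 \qquad R=\max_{x\ne y}R_{xy}.
\end{gather*}
Thus $R_{xy}$ is the effective resistance for the conductances $v_e$. The
quantity $\En(a)$ is the variance that $a\cdot X$ would have if the $X_e$
were independent Gaussians of variance $v_e$, conditioned on $\partial X$.

\begin{thm}\label{main}
Suppose that $R\log n\le c$. Then the following hold.
\begin{enumerate}
\item For every $a\in\mathbb{R}^E$,
\[ \Var(a\cdot X)=\bigl(1+O(R\log n)\bigr)\,\En(a). \]
\item For all distinct vertices $x,y$,
\[
 \frac{Z(b+\one_y-\one_x)\,Z(b+\one_x-\one_y)}{Z(b)^2}
 =1-\bigl(1+O(R\log n)\bigr)R_{xy}.
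\]
\item Let $C\sqrt{R\log n}\le\eps\le1$. Then $G$ can be coupled with
independent variables $\xi_e$, uniform on $[0,1]$, so that with
probability at least $1-\exp(-c\eps^2/R)$,
\[
 \{e:\xi_e<p_e-\eps v_e\}\subseteq G\subseteq\{e:\xi_e\le p_e+\eps v_e\}.
\]
\item $\Sigma_{ef}=O(Rv_ev_f)$ for $e\ne f$, and\/
$\sum_{f\ne e}\Sigma_{ef}^2/v_f=O(Rv_e^2)$ for every $e$.
\item Fix a vertex $o$ and put $h(x)=\log Z(b+\one_x-\one_o)$. Then, for
every $e$,
\[ \logit p_e=\log w_e-(\nabla h)_e+O(R). \]
\end{enumerate}
\end{thm}

The proof is postponed to Section~\ref{s:proof}. Part (iii) traps every
increasing function of $G$, such as a subgraph count or the permanent,
between its values on two graphs with independent edges. In the language
of statistical mechanics, part (ii) asserts long-range order. For small
subgraphs we also obtain probabilities with a small relative error.

\begin{cor}\label{patterns}
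Suppose that $R\log n\le c$. Let $F_1,F_0$ be disjoint subsets of $E$ with
$\abs{F_1}+\abs{F_0}=f\le c/R$. Then the probability that $G$ contains
$F_1$ and avoids $F_0$ is
\[ e^{O(Rf^2)}\prod_{e\in F_1}p_e\prod_{e\in F_0}(1-p_e). \]
\end{cor}

\begin{proof}
Condition on the edges one at a time, deleting each from the host. While
the largest resistance is at most $4R$, Theorem~\ref{main}(iv) shows that
a step multiplies each remaining $p_e$ and $1-p_e$ by $1+O(R)$. So the
conductances stay within a factor 2 of their initial values. Since
$v_e(\nabla g)_e^2\le R\norm{\nabla g}^2$, the deleted edges account for
at most half of $\norm{\nabla g}^2$, for any $g$. Hence the bound $4R$
persists through all $f$ steps.
\end{proof}

Adding a gradient to $a$ changes $a\cdot X$ by a constant, so the
normalisation in the next result loses no generality.

\begin{cor}\label{clt}
Suppose that $R\log n\le c$ and $\norm{a}^2=\En(a)=1$. Put
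$\eta=\sqrt R+\max_e\abs{a_e}$. Then, for $\abs u\le c/\eta$,
\[
 \log\E e^{u\,a\cdot(X-p)}
 =\tfrac12u^2\bigl(1+O(R\log n+\eta\abs u)\bigr).
\]
In particular $a\cdot(X-p)$ is asymptotically standard normal if
$R\log n\to0$ and $\max_e\abs{a_e}\to0$.
\end{cor}

\begin{proof}
Replace $w_e$ by $w_ee^{ua_e}$. While the conductances are within a factor
2 of their values at $u=0$, part (iv) and the Cauchy--Schwarz inequality
give
\[
 \frac{d}{du}\logit p_e=a_e+\sum_{f\ne e}\frac{\Sigma_{ef}a_f}{v_e}=O(\eta).
\]
Hence, for $\abs u\le c/\eta$, they change by factors $1+O(\eta\abs u)$.
The second derivative of the logarithm in the statement is the variance of
$a\cdot X$ for the new weights, and part (i) applies to it.
\end{proof}

\medskip

The hypothesis of Theorem~\ref{main} needs the numbers $v_e$ only up to a
constant factor. Sometimes they are known exactly. If $\Gamma$ is any
bipartite graph with even degrees, and $G$ has half the degree of $\Gamma$
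at each vertex, then complementation gives $p_e=\frac12$ for the uniform
distribution. If $\Gamma$ is edge-transitive and $G$ is regular, then
again all $p_e$ are equal.

For example, fix $D$, let $L\ge4$ be even, and form $\Gamma$ from the
torus $\mathbb{Z}_L^D$ by replacing each vertex by $W$ vertices and each
edge by $K_{W,W}$. Let $G$ be a uniformly random $d$-regular spanning
subgraph, where $d\le DW$. Separating the functions that are constant on
the blocks from their orthogonal complement gives
$R=O\bigl((1+\rho/W)/d\bigr)$, with constants depending on $D$. Here
$\rho$ is the largest resistance in the torus, which has order $L$,
$\log L$ or $1$ according as $D=1$, $D=2$ or $D\ge3$. So for $D\ge2$ the
theorem applies whenever $d/\log n\to\infty$, although the spectral gap of
$\Gamma$ has order $L^{-2}$.

Two examples show the limits of the theorem. For $d$-regular subgraphs of
$K_{n/2,n/2}$ with $d\le n/4$, the resistance $R$ has order $1/d$. The
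lower graph in part (iii) then has a vertex of degree greater than $d$,
with high probability, unless $\eps\ge c\min\{1,\sqrt{R\log n}\,\}$. Thus
both the hypothesis and the error in part (iii) are optimal. Next take
$D=1$ above, with $d=W$ odd, and let $a\cdot X$ count the edges of $G$
between two adjacent blocks. Its mean is $W^2/2$, so its variance is at
least $\frac14$, while $\En(a)\le W^2/(4L)$. These are not comparable when
$L/W^2\to\infty$, although adjacent vertices are at resistance $O(1/W)$.
So it is not enough to bound the resistance between adjacent vertices.

\medskip

For general degrees the hypothesis can often be read off from the maximum
entropy matrix of~\cite{Barv}. Call $\lambda\in(0,1)^E$ a \emph{fractional
solution} if $\partial\lambda=b$. The polytope
$\{\omega\in[0,1]^E:\partial\omega=b\}$ has integral vertices, by total
unimodularity. The standard theory of exponential
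families~\cite[Section~3]{WJ} therefore shows that each fractional
solution is the vector of edge probabilities for some positive weights.
Moreover, $\log w$ is unique modulo gradients and depends continuously on
the fractional solution.

Suppose that fractional solutions exist, and let $\lambda$ be the one
maximising the entropy
$-\sum_e\bigl(\lambda_e\log\lambda_e+(1-\lambda_e)\log(1-\lambda_e)\bigr)$.
Let $R_0$ be the largest resistance for the conductances
$\lambda_e(1-\lambda_e)$. Let $\Lambda$ be the largest value of
$\sum_e\abs{I_e}$, where $I$ is the unit electrical current between two
vertices for any conductances within a factor 2 of these.

\begin{thm}\label{maxent}
If $R_0(\Lambda+\log n)\le c$, then the uniform distribution on
$\B(\svec,\tvec,H)$ has $R\le2R_0$ and
$p_e=\lambda_e+O(R_0\Lambda)\,\lambda_e(1-\lambda_e)$ for all $e$.
\end{thm}

\begin{proof}
For $\eta\in\mathbb{R}^E$, let $\lambda(\eta)$ be the fractional solution
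that maximises the entropy plus $\eta\cdot\lambda$. Then
$\logit\lambda(\eta)-\eta$ is a gradient. Put
$u=\frac{d}{dt}\logit\lambda(t\eta)$, and use the conductances $v'$
belonging to $\lambda(t\eta)$. We have $u=\eta+\nabla g$ for some $g$, and
$\partial(v'u)=0$. If $I$ is the unit current from $e^-$ to $e^+$, it
follows that $I\cdot u=0$, so $u_e=\eta_e-I\cdot\eta$. Therefore
\begin{equation}\label{stable}
 \abs{\logit\lambda_e(\eta)-\logit\lambda_e}\le2\Lambda\max_f\abs{\eta_f},
\end{equation}
provided that the right side is less than $\log2$.

Let $\eta$ lie in the cube $[-CR_0,CR_0]^E$. By~\eqref{stable} the network
of $\lambda(\eta)$ has resistances at most $2R_0$. Take weights $w$ whose
edge probabilities are $\lambda(\eta)$, and define
$\Phi(\eta)=\logit\lambda(\eta)-\log w+\nabla h$, with $h$ as in
Theorem~\ref{main}(v). This is unchanged when a gradient is added to
$\log w$, so $\Phi$ is continuous. By part (v) it maps the cube into
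itself if $C$ is large enough. Brouwer's theorem gives a fixed point. At
that point $\log w$ is a gradient, so the distribution is uniform and
$p=\lambda(\eta)$. Now apply~\eqref{stable}.
\end{proof}

The Cauchy--Schwarz inequality gives $\Lambda\le n\sqrt{R_0}$. Thus
$R_0\le cn^{-2/3}$ is sufficient for any $H$, and this includes the range
of~\cite{GM}.

\section{Random digraphs and orientations}\label{s:digraphs}

Now let $H$ be a digraph on $n$ vertices. Let $\D(\svec,\tvec,H)$ be the
set of simple digraphs with out-degrees $\svec$ and in-degrees $\tvec$
that use no arc of $H$. Split each vertex $x$ into $x^-$ and $x^+$, and
represent each permitted arc $xy$ by the edge $x^-y^+$. This identifies
$\D(\svec,\tvec,H)$ with a set of bipartite graphs, so everything in
Section~\ref{s:graphs} applies, with resistances measured in the split
network. In particular, a random $d$-regular digraph with $d\le n/2$ has
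$R=O(1/d)$.

Orientations are not a special case of Section~\ref{s:graphs}, but the
same proof covers them. Let $\Gamma$ be any simple graph on $n$ vertices,
and name the ends of each edge $e^-$ and $e^+$ arbitrarily. Encode an
orientation by setting $X_e=1$ if $e$ points to $e^+$, and $X_e=0$
otherwise. Specifying the in-degrees is the same as specifying
$\partial X$.

\begin{thm}\label{orient}
With this encoding, Theorems~\ref{main} and~\ref{maxent} and
Corollaries~\ref{patterns} and~\ref{clt} hold for a random orientation of
$\Gamma$ with specified in-degrees.
\end{thm}

\begin{proof}
Neither Section~\ref{s:proof} nor the deductions in
Section~\ref{s:graphs} use the bipartition.
\end{proof}

This includes tournaments with given scores. For Eulerian orientations we
have $p_e=\frac12$, and the hypothesis concerns $\Gamma$ alone.

\begin{cor}\label{euler}
Let $\Gamma$ be an Eulerian graph whose effective resistances, for unit
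conductances, are at most $\rho$. Let $C\sqrt{\rho\log n}\le\eps\le1$.
Erase each edge independently with probability $\eps/2$ and orient the
others by independent fair coins. This partial orientation can be coupled
with a uniformly random Eulerian orientation that extends it with
probability at least $1-\exp(-c\eps^2/\rho)$.\qed
\end{cor}

\section{Proof of Theorem~\ref{main}}\label{s:proof}

We allow $\Gamma$ to be any loopless multigraph with at least two
vertices, and prove the theorem with $\log N$ in place of $\log n$, where
$N\ge\max\{\abs V,\abs E\}$. We also allow weights of the form
$w(\omega)=\prod_ew_e(\omega_e)$ with $w_e(0),w_e(1)\ge0$. If $Z(b)>0$,
the resulting law $\mu$ of $X$ is called a \emph{Gibbs measure}.
Conditioning on $X_e$ sets one weight to zero and gives another Gibbs
measure. Terms with $v_e=0$ are omitted from sums that have $v_e$ in a
denominator.

\begin{proof}[Outline of the proof]
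The difference of two independent samples is an Eulerian digraph. In
Subsections~\ref{s:strands} and~\ref{s:count} we split it into random
trails and define a parameter $\kappa$, which measures how many trails
join the worst pair of vertices. We then assume for a while that
$\kappa\ge C\log N$. Subsection~\ref{s:energy} shows that a Dirichlet
energy is nearly conserved when the vertices are eliminated in random
order. This yields correlation bounds in Subsection~\ref{s:corr}, and
these yield the coupling in Subsection~\ref{s:coupling}. The coupling
shows that the difference of two samples conducts as well as its
expectation, which gives $\kappa\approx1/R$ in Subsection~\ref{s:resist}.
So there is a range of values that $\kappa$ cannot take, and a continuity
argument in Subsection~\ref{s:finish} removes the assumption.
\end{proof}

Several ingredients have precedents. Random pairings at the vertices were
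used for Eulerian orientations by Schrijver~\cite{Schrijver}, and for the
difference of two configurations by McQuillan~\cite{McQ}, among others.
Subsection~\ref{s:energy} is modelled on the randomised Gaussian
elimination of Kyng and Sachdeva~\cite{KS} and its Eulerian
version~\cite{CKK}. The process in Subsection~\ref{s:coupling} is a
localisation scheme in the sense of Chen and Eldan~\cite{CE}.

\subsection{Splitting two samples into strands}\label{s:strands}

Let $X,X'$ be independent with law $\mu$, and put
\[ S=X+X',\qquad \sigma=X-X',\qquad U=\{e:S_e=1\}. \]
Direct calculation gives $\Prob(e\in U)=2v_e$ and
\begin{equation}\label{covU}
 \Cov(\one_{e\in U},\one_{f\in U})
 =2(1-2p_e)(1-2p_f)\Sigma_{ef}+4\Sigma_{ef}^2 .
\end{equation}
Direct $e\in U$ towards $e^+$ if $\sigma_e=1$ and towards $e^-$ otherwise.
Since $\partial\sigma=0$, this orientation is Eulerian. Since $w(X)w(X')$
depends only on $S$, it is a uniformly random Eulerian orientation of $U$
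when $S$ is given.

Fix a nonempty set $T\subseteq V$ of \emph{terminals}. We maintain a set
$A\supseteq T$ of surviving vertices and a partition of $U$ into directed
trails, called \emph{strands}. A strand is \emph{open} if its ends are
distinct, in which case they lie in $A$, and \emph{closed} otherwise.
Initially $A=V$ and the strands are single edges. In one step we choose
$z\in A\setminus T$ uniformly, join the open strands entering $z$ to those
leaving $z$ by a uniformly random bijection, and remove $z$ from $A$.
Closed strands are never altered. The process ends when $A=T$.

The \emph{record} $\F_j$ consists of $S$, the first $j$ eliminated
vertices and the unordered pairs of strands that were joined. It does not
include directions. A bijection at a vertex with $2d$ open strands has
probability $1/d!$ whatever the directions are. So, given $S$, a record is
equally likely for all $\sigma$ that direct each of its strands
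consistently. This remains true if we run the process on any $\sigma$ with
$\partial\sigma=0$ outside $T$. In particular:
\begin{quote}
Given $\F_j$, the directions of the strands are uniformly distributed,
subject to in-degree equalling out-degree at each vertex of $A$.
\end{quote}
The closed strands therefore have independent uniform directions.

We realise the processes for all $T$ on one probability space. At every
vertex choose, once and for all, a uniform bijection from the entering
edges to the leaving edges. This splits $U$ into circuits. Cut the
circuits at each visit to $A$, and call the pieces with distinct ends
\emph{$A$-passages}. When $z$ is eliminated, match each passage entering
$z$ with the next passage on its circuit. Given $\sigma$ and the
bijections outside $A$, this matching is uniform, by symmetry among the
passages leaving $z$. We use it to join the strands. By induction, the
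open strands correspond to the $A$-passages and have the same first and
last edges.

Let $2m_{xy}$ be the number of $\{x,y\}$-passages. This is the final
number of open strands when $T=\{x,y\}$. Whenever $x,y\in A$, each
$\{x,y\}$-passage begins or ends with its own $A$-passage at $x$, so
\begin{equation}\label{degree}
 \text{at least $2m_{xy}$ open strands have an end at $x$.}
\end{equation}

\subsection{Counting the strands between two vertices}\label{s:count}

A real polynomial is \emph{stable} if it does not vanish when all its
variables lie in the open upper half-plane. Differentiating, or giving a
variable a real value, turns a stable polynomial into a stable polynomial
or zero~\cite[Lemma~2.4]{Wagner}. The polynomial
\begin{equation}\label{poly}
 \prod_e\bigl(w_e(0)u_{e^-}+w_e(1)u_{e^+}\bigr)
\end{equation}
is stable, and it equals a monomial times $\sum_{b'}Z(b')u^{b'}$. Fix
$x\ne y$ and put $\delta=\one_y-\one_x$. Extracting coefficients in the
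other variables, we see that the Laurent polynomial
$\sum_jZ(b+j\delta)u^j$ has only real zeros.

We need two facts about nonzero polynomials $P,Q$ with nonnegative
coefficients. First, if both have only real zeros, then so does their
coefficientwise product, unless it vanishes~\cite{Malo}. Second, if all
their convex combinations have only real zeros, then for every $\rho>0$
the numbers of zeros of $P$ and $Q$ in $[-\rho,0]$ differ by at most
one~\cite[Section~3]{CS}.

For two systems of weights, with total weights $Z$ and $Z'$, define
\[ W(u)=\sum_jZ(b+j\delta)\,Z'(b-j\delta)\,u^j . \]
If $W$ is not identically zero then, by the first fact, its nonzero zeros
are negative numbers $-\rho_1,-\rho_2,\ldots$. Put
$\varphi(\rho)=\rho/(1+\rho)^2$ and $k(W)=2\sum_i\varphi(\rho_i)$. This is
twice the variance of the distribution with generating function
$W(u)/W(1)$. Since
$\abs{e^{i\theta}+\rho}^2=(1+\rho)^2\bigl(1-4\varphi(\rho)\sin^2\frac\theta2\bigr)$,
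\begin{equation}\label{circle}
 \abs{W(e^{i\theta})}\le W(1)\exp\bigl(-k(W)\sin^2\tfrac\theta2\bigr).
\end{equation}
Also $k(W)=-2\int_0^\infty\varphi'(\rho)\,n_W(\rho)\,d\rho$, where
$n_W(\rho)$ counts the zeros of $u^NW(u)$ in $[-\rho,0]$, and
$\int_0^\infty\abs{\varphi'}=\frac12$. Now $W$ is linear in the pair of
weights of any one edge in one system. So the second fact shows that
\emph{changing such a pair changes $k(W)$ by at most $1$}, provided that
$W$ remains nonzero.

When both systems are the weights of $\mu$, write $k_{xy}=k(W)$. Define
\[
 \kappa=\min_{x\ne y}k_{xy},\qquad
 \Delta_{xy}=1-\frac{Z(b+\delta)Z(b-\delta)}{Z(b)^2}.
\]

\begin{lemma}\label{count}
Write $k$, $m$, $\Delta$ for $k_{xy}$, $m_{xy}$, $\Delta_{xy}$.
\begin{enumerate}
\item Conditioning $\mu$ on the state of one edge changes $k$ by at most
$2$.
\item We have $\Delta=\E\frac1{m+1}\ge\frac1{k+1}$ and $k\le N$. Moreover
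$k$ is a continuous function of the law of $m$.
\item If $F\subseteq E$ and $\abs F\le2$, then
$\Prob\bigl(m\le0.9k\mid(S_e)_{e\in F}\bigr)\le3Ne^{-k/200}$.
\item If $k\ge400\log N$, then $\E m=k+O(1)$, $\Delta=k^{-1}+O(k^{-2})$
and\/ $\Var\frac1{m+1}=O(k^{-3})$.
\end{enumerate}
\end{lemma}

\begin{proof}
Part (i) has just been shown. Fix possible values of $S$ on $F$. Let
$W^*_j$ be the total weight of the pairs $(\omega,\omega')$ with
$\partial\omega=b+j\delta$ and $\partial\omega'=b-j\delta$ whose sum takes
these values. Run the elimination on such pairs with $T=\{x,y\}$. A final
record with $2m$ open strands arises from the value $j$ exactly when $m+j$
of them point to $y$. All directions of the strands have the same weight,
so there is a probability distribution $\nu$ such that $W^*_j$ is
proportional to
\begin{equation}\label{mixture}
 \sum_m\nu(m)\binom{2m}{m+j}4^{-m}.
\end{equation}
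Taking $j=0$, the conditional law of $m$ is proportional to
$\nu(m)\beta_m$, where $\beta_m=\binom{2m}m4^{-m}$.

The polynomial $W^*(u)=\sum_jW_j^*u^j$ is a sum of at most four
polynomials $W$, each obtained from that of $\mu$ by at most four changes
of weights. Apply~\eqref{circle} to each, with $q=\sin^2\frac\theta2$.
By~\eqref{mixture}, we get
\begin{equation}\label{laplace}
 \E_\nu(1-q)^m=W^*(e^{i\theta})/W^*(1)\le e^{-(k-4)q}\qquad(0\le q\le1).
\end{equation}
Markov's inequality with $q=0.1$ gives $\nu(m\le0.9k)\le e^{0.4-k/200}$.
Since $1/(N+1)\le\beta_m\le1$, part (iii) follows.

Now take $F$ empty. Comparing $j=1$ with $j=0$ in~\eqref{mixture} gives
$1-\Delta=\E\frac m{m+1}$. Computing the variance of $j$ gives
$k=\E_\nu m=\E(m/\beta_m)/\E(1/\beta_m)$. As $\beta_m$ decreases,
$\E m\le k$, and Jensen's inequality completes part (ii).

For empty $F$, \eqref{laplace} holds with $k$ in place of $k-4$. Expanding
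at $q=0$ gives $\E_\nu m(m-1)\le k^2$, so $\Var_\nu m\le k$. In part (iv),
the event $m\le0.9k$ has probability $O(k^{-10})$ under both laws. Outside
it, Stirling's formula shows that $\sqrt{\pi k}\,\beta_m$ is bounded and
equals $1+O((\abs{m-k}+1)/k)$. Hence $\E(m-k)^2=O(k)$ and $\E(m-k)=O(1)$.
Expanding $1/(m+1)$ about $m=k$ gives the other two estimates.
\end{proof}

Until the end of Subsection~\ref{s:resist} we assume nothing about $R$,
but suppose instead that
\begin{equation}\label{assume}
 \kappa\ge C_0\log N,
\end{equation}
where $C_0$ is a large absolute constant. Implied constants will not
depend on $C_0$. Put $\ell=\kappa^{-1}\log N$, and let $\G$ be the event
that $m_{xy}>0.9k_{xy}$ for all $x\ne y$. By Lemma~\ref{count}(iii),
\begin{equation}\label{good}
 \Prob\bigl(\G^c\mid(S_e)_{e\in F}\bigr)\le N^{-10}\qquad(\abs F\le2).
\end{equation}

\subsection{Following the energy through the elimination}\label{s:energy}

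For $a\in\mathbb{R}^E$ and a strand $\gamma$, traversed in a chosen
direction, let $a(\gamma)$ be the sum of $\pm a_e$ along $\gamma$. The
sign is $+$ when $e$ is traversed from $e^-$ to $e^+$. With minima taken
over functions $g$ that vanish on $T$, define
\[
 \En_T(a)=\min_g\,\norm{a+\nabla g}^2,\qquad
 \En_j=\min_g\sum_\gamma(a+\nabla g)(\gamma)^2,
\]
where the sum is over all strands after $j$ steps. The final value is
$\Eend=\sum_\gamma a(\gamma)^2$. Clearly
\begin{equation}\label{crude}
 \E\En_0\le2\En_T(a),\qquad \En_j\le N\sum_{e\in U}a_e^2 .
\end{equation}

Two cases matter most. If $\abs T=1$, all final strands are closed and
have independent directions. If $T=\{x,y\}$ and $a=\nabla\one_y$, then
$\En_j$ is the effective conductance between $x$ and $y$ in the graph of
open strands. Thus
\begin{equation}\label{cases}
\begin{aligned}
 \En_T(a)&=\En(a),&\quad \E\Eend&=2\Var(a\cdot X)&\quad&\text{in the first case},\\
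 \En_T(a)&=1/R_{xy},& \Eend&=2m_{xy}&&\text{in the second}.
\end{aligned}
\end{equation}

\begin{lemma}\label{energy}
For all $T$, $a$ and $j$,
\begin{align}
 \E(\Eend\one_\G\mid\F_j)&\le(1+O(\ell))\,\En_j,\label{upper}\\
 \E\Eend&=\E\En_0+O(\ell)\,\En_T(a).\label{conserve}
\end{align}
\end{lemma}

\begin{proof}
Consider a step before which $\Prob(\G\mid\F_j)>0$. Let $z$ be the vertex
eliminated, with $2d$ open strands. By~\eqref{degree}, $d\ge0.9\kappa$.
Take a minimiser $a+\nabla g$ for $\En_j$, and let
$\alpha\in\mathbb{R}^{2d}$ list its values on these strands, traversed
towards $z$. Minimality gives $\one\cdot\alpha=0$. Writing $\abs\alpha$
for the Euclidean norm, the sum of $\abs\alpha^2$ over all choices of $z$
is at most $2\En_j$.

Let $\zeta_\gamma=1$ if $\sigma$ directs $\gamma$ into $z$, and
$\zeta_\gamma=-1$ otherwise. If we continued the elimination with $z$ as
the only terminal, these strands would be joined in pairs into closed
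strands with independent directions. Then $\zeta\cdot\alpha$ would be a
sum of independent terms $\pm(\alpha_\gamma-\alpha_{\gamma'})$. Hence
\begin{equation}\label{star}
 \E\bigl((\zeta\cdot\alpha)^2\mid\F_j,z\bigr)\le2\abs\alpha^2 .
\end{equation}

Let $M$ be the symmetric permutation matrix of the matching chosen at $z$.
Given $\sigma$, its mean is $(\one\one\T-\zeta\zeta\T)/(2d)$. If we keep
the same $g$, the sum of squares changes by $-\alpha\T M\alpha$.
By~\eqref{star}, the mean of this change lies between $0$ and
$\abs\alpha^2/d$. Averaging over $z$, we obtain
\[
 \E(\En_{j+1}\mid\F_j)\le
 \Bigl(1+\frac{3}{\kappa\,\abs{A\setminus T}}\Bigr)\En_j .
\]
The product of these factors is $1+O(\ell)$. Backward induction on $j$
gives~\eqref{upper}, whose left side is zero if $\Prob(\G\mid\F_j)=0$.

Neither side of~\eqref{conserve} changes if we add to $a$ the gradient of
a function vanishing on $T$, so assume $\norm a^2=\En_T(a)$.
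By~\eqref{good} and~\eqref{crude}, the event $\G^c$ contributes at most
$2N^{-9}\En_T(a)$ to $\E\Eend$. This proves the upper bound
in~\eqref{conserve}.

For the lower bound we must allow for the change in the minimiser.
Consider a step before which $\Prob(\G\mid\F_j)\ge\frac12$. For distinct
$x,y\in A$, we may continue from the current record with terminals
$\{x,y\}$ and apply the proof of~\eqref{upper} to $\nabla\one_y$. This
shows that all resistances in the current graph of open strands are at
most $2/\kappa$.

Consider the functions $f$ on $A$ that vanish on $T$ and are harmonic at
$z$ in this graph. They form a Euclidean space with norm given by
$\abs f^2=\sum_\gamma\nabla f(\gamma)^2$. Let $Bf\in\mathbb{R}^{2d}$ list
the values of $\nabla f$ on the strands at $z$, traversed towards $z$, and
let the vectors $B_\gamma$ be the rows of $B$. Then
\[
 B\T\one=0,\qquad B\T B\preceq I,\qquad \abs{B_\gamma}^2\le2/\kappa .
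\]
After the step the value of a function at $z$ is irrelevant, so
\[
 \En_{j+1}=\min_f\,
 \bigl(\En_j+\abs f^2-(\alpha+Bf)\T M(\alpha+Bf)\bigr).
\]
If $B\T MB\preceq\frac12I$, completing the square gives
\begin{equation}\label{square}
 \En_{j+1}\ge\En_j-\alpha\T M\alpha-2\abs{B\T M\alpha}^2 .
\end{equation}

We use the following consequence of~\cite[Corollary~10.3]{MJCFT}. Let
$Y_{\gamma\gamma'}$, for $1\le\gamma,\gamma'\le d$, be symmetric matrices
of order at most $N$. Suppose that each of them, and also
$d^{-1}\sum Y_{\gamma\gamma'}^2$, has spectral norm at most $\rho$. For a
uniformly random permutation $\pi$, put $Y=\sum_\gamma Y_{\gamma\pi(\gamma)}$.
Then $Y-\E Y\preceq\frac12I$ with probability at least $1-Ne^{-c/\rho}$.

Given $\sigma$, the matrix $B\T MB$ has this form, with
$Y_{\gamma\gamma'}=B_\gamma B_{\gamma'}\T+B_{\gamma'}B_\gamma\T$ for
$\gamma$ entering and $\gamma'$ leaving $z$. Its mean is negative
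semidefinite. Also
$Y_{\gamma\gamma'}^2\preceq\frac4\kappa(B_\gamma B_\gamma\T+B_{\gamma'}B_{\gamma'}\T)$,
so we can take $\rho=4/\kappa$. Thus~\eqref{square} fails with probability
at most $Ne^{-c\kappa}$, and in any case its right side is at most
$2\En_j$.

To bound the last term of~\eqref{square}, split $M\alpha$ into its parts
on the entering and the leaving strands. Given $\sigma$, each part is a
uniformly random permutation of $d$ entries of $\alpha$. Its mean has
squared norm $(\zeta\cdot\alpha)^2/(4d)$, and its covariance matrix is at
most $\abs\alpha^2/(d-1)$ times the identity. So its image under $B\T$ has
mean squared norm at most
\[
 \frac{(\zeta\cdot\alpha)^2}{4d}+\frac{\abs\alpha^2}{d-1}\cdot\frac{2d}{\kappa}.
\]
By~\eqref{star} this has expectation $O(\abs\alpha^2/\kappa)$. Since
$-\alpha\T M\alpha$ has nonnegative mean, we conclude that
\[
 \E(\En_{j+1}\mid\F_j)\ge
 \Bigl(1-\frac{C}{\kappa\,\abs{A\setminus T}}-2Ne^{-c\kappa}\Bigr)\En_j .
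\]

Stop the process if $\Prob(\G\mid\F_j)$ falls below $\frac12$. The stopped
energy has mean at least $(1-O(\ell))\E\En_0$. Given $e\in U$, stopping
has probability at most $2N^{-10}$, by~\eqref{good} and Doob's inequality.
By~\eqref{crude}, it therefore contributes at most $4N^{-9}\En_T(a)$ to
this mean. The lower bound in~\eqref{conserve} follows.
\end{proof}

Combining the lemma with \eqref{crude}, \eqref{cases} and
Lemma~\ref{count}(iv), we have
\begin{equation}\label{half}
 \E\Eend\le(2+O(\ell))\norm a^2,\qquad
 \Var(a\cdot X)\le2\norm a^2,\qquad R\le2/\kappa .
\end{equation}

\subsection{Bounding the correlations}\label{s:corr}

Write $\norm I_*^2=\sum_eI_e^2/v_e$ for the dual norm. For
$\delta=\one_y-\one_x$, let $I^\pm$ be the change in the vector of edge
probabilities when $b$ is replaced by $b\pm\delta$ and the weights are
kept fixed.

\begin{lemma}\label{corr}
We have $\Sigma_{ef}=O(v_ev_f/\kappa)$ for $e\ne f$, and\/
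$\sum_{f\ne e}\Sigma_{ef}^2/v_f=O(v_e^2/\kappa)$. Moreover, with
$\Delta=\Delta_{xy}$,
\[
 I_e^\pm=O(\Delta v_e),\qquad \norm{I^+-I^-}_*^2\le5\Delta,\qquad
 \norm{I^++I^-}_*^2=O(\Delta^3).
\]
\end{lemma}

\begin{proof}
Take $T=\{e^-,e^+\}$ and suppose that $e\in U$. Then $e$ is one of the
$2m$ final open strands, and the directions of any two of these have
correlation $-1/(2m-1)$. If $a_e=0$, it follows that
\begin{equation}\label{pair}
 \bigl|\E(\sigma_e\,a\cdot\sigma\mid\F_{\mathrm{end}})\bigr|
 \le\frac1{2m-1}\sum_{\gamma\text{ open}}\abs{a(\gamma)}
 \le\Bigl(\frac{\Eend}{2m-1}\Bigr)^{1/2}.
\end{equation}
Note that $\E\sigma_e\sigma_f=2\Sigma_{ef}$. Taking $a=\one_f$ in the
first inequality, and using \eqref{good} and~\eqref{covU}, gives
\[
 \abs{\Sigma_{ef}}=O(1/\kappa)\Prob(e,f\in U)
 =O(1/\kappa)\bigl(v_ev_f+\abs{\Sigma_{ef}}\bigr).
\]
This is the first claim, and it implies
$\Prob(f\in U\mid e\in U)\le3v_f$. Now \eqref{good}, \eqref{crude}
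and~\eqref{upper} give $\E(\Eend\mid e\in U)=O(\norm a^2)$. The
Cauchy--Schwarz inequality applied to~\eqref{pair} yields
$\Cov(X_e,a\cdot X)=O(v_e\kappa^{-1/2}\norm a)$, and the second claim
follows by duality.

Next take $T=\{x,y\}$, and run the elimination on a pair of independent
samples for $b+\delta$ and $b-\delta$. As in~\eqref{mixture}, the law of
the final record has density $m/((m+1)(1-\Delta))$ with respect to its law
for $(X,X')$. Given the record, a uniformly random set of $m+1$ open
strands points to $y$. Traversing open strands towards $y$, we obtain
\begin{align*}
 (1-\Delta)\,a\cdot(I^+-I^-)
   &=\E\Bigl(\frac1{m+1}\sum_{\gamma\text{ open}}a(\gamma)\Bigr),\\
 (1-\Delta)\,a\cdot(I^++I^-)&=-\Cov\Bigl(\frac1{m+1},\,a\cdot S\Bigr).
\end{align*}
By Cauchy--Schwarz and~\eqref{half}, the first right side is at most
$(2\Delta\E\Eend)^{1/2}\le(2+O(\ell))\sqrt\Delta\,\norm a$. The second is
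$O(\Delta^{3/2}\norm a)$, by \eqref{half} and Lemma~\ref{count}(iv). These
give the two norm bounds. For $a=\one_e$, both right sides are
$O(\Delta v_e)$, because $\E(\frac1{m+1}\mid S_e)=O(\Delta)$
by~\eqref{good}, and $\E\abs{S_e-2p_e}\le4v_e$.
\end{proof}

\subsection{Constructing the coupling}\label{s:coupling}

\begin{lemma}\label{coupling}
If $C\sqrt\ell\le\eps\le1$, then there is a coupling for which the
inclusions in Theorem~\ref{main}(iii) hold with probability at least
$1-\exp(-c\eps^2\kappa)$.
\end{lemma}

\begin{proof}
Edges with $v_e=0$ can be ignored. For the others, and for
$0\le t\le1/\eps$, put
\[ l_e=\frac{v_e}{1-p_e+t},\qquad r_e=\frac{v_e}{p_e+t}. \]
The interval $[p_e-l_e,p_e+r_e]$ starts as $[0,1]$ and finishes inside
$[p_e-\eps v_e,p_e+\eps v_e]$. We have $l_e,r_e\ge\eps v_e/2$ and
$l_er_e/(l_e+r_e)=v_e/(1+2t)$. Choose the independent labels $\xi_e$, and
call $e$ \emph{undecided} while its label lies in its interval. The label
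of an undecided edge exits on the left and on the right at the respective
rates
\[
 q_e^1=\frac{-\dot l_e}{l_e+r_e}=\frac{l_e/r_e}{1+2t},\qquad
 q_e^0=\frac{-\dot r_e}{l_e+r_e}=\frac{r_e/l_e}{1+2t}.
\]

We define Gibbs measures $\mu_t$, starting from $\mu_0=\mu$. Write $\pi_e$
for the edge probabilities of $\mu_t$, and $v_e^t=\pi_e(1-\pi_e)$. When
$\xi_e$ exits on the left, condition on $X_e=1$. When it exits on the
right, condition on $X_e=0$. Between exits, change the weights of the
undecided edges according to
\[
 \frac{d}{dt}\log w_e(1)=-\frac{q_e^1}{\pi_e}+\frac{q_e^0}{1-\pi_e}.
\]
The two kinds of exit multiply $\mu_t(\omega)$ by
$1+(\omega_e-\pi_e)/\pi_e$ and by $1-(\omega_e-\pi_e)/(1-\pi_e)$. The
continuous change compensates these jumps exactly, so $\mu_t(\omega)$ is a
martingale for the filtration generated by the exits.

For an undecided edge put $\theta_e=p_e-l_e+(l_e+r_e)\pi_e$, so that
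initially $\theta_e=p_e$. Freeze $\theta_e$ at its value just before the
exit of $\xi_e$. Let $\tau$ be the first time at which
\begin{equation}\label{stop}
 \abs{\theta_e-p_e}\ge\frac{\eps v_e}{20}\ \text{ for some $e$},
 \quad\text{or}\quad
 \Delta_{xy}(\mu_t)\ge\frac{3(1+2t)^{3/2}}{\kappa}\ \text{ for some $x,y$},
\end{equation}
and let $\tau=1/\eps$ if there is no such time. Finally, sample $X$ from
$\mu_\tau$. By optional stopping $X$ has law $\mu$. If \eqref{stop} never
occurs then the required inclusions hold, so it remains to bound the
probability of~\eqref{stop}.

Before time $\tau$, the ratio of $\pi_e/(1-\pi_e)$ to $l_e/r_e$ lies in
$[\frac9{11},\frac{11}9]$ for every undecided edge. In particular the
process is well defined, and
\begin{equation}\label{rates}
 \frac{q_e^1}{\pi_e^2}+\frac{q_e^0}{(1-\pi_e)^2}\le\frac{2.1}{(1+2t)\,v_e^t},
 \qquad (l_e+r_e)\,v_e^t\le\frac{2v_e}{1+2t}.
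\end{equation}
Also, by Lemma~\ref{count}(ii),
\[
 \kappa(\mu_t)\ge\tfrac13\kappa(1+2t)^{-3/2}-1
 \ge\tfrac1{16}\eps^2\kappa-1\ge C_0\log N+2,
\]
if $C$ is large enough. So Lemma~\ref{corr} applies to $\mu_t$.

We use Freedman's inequality in continuous time~\cite[Lemma~2.1]{vdG}. A
martingale with jumps bounded by $J$ and predictable quadratic variation
at most $Q$ rises by $u$ above its initial value with probability at most
$\exp(-u^2/(2Q+2Ju))$.

The change in the weight of $e$ contributes $-(1-\pi_e)q_e^1+\pi_eq_e^0$
to $\dot\pi_e$. In $\dot\theta_e$, this cancels the motion of $l_e$ and
$r_e$. Hence $\theta_e$ is a martingale, made up of the compensated jumps
caused by the other edges. By Lemma~\ref{corr} and~\eqref{rates}, its
jumps are $O(v_e\eps^{-1/2}/\kappa)$, and its quadratic variation grows at
rate at most
\[
 (l_e+r_e)^2\,\frac{2.1}{1+2t}\sum_{f\ne e}\frac{\Sigma_{ef}(\mu_t)^2}{v_f^t}
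 =O\Bigl(\frac{v_e^2}{\kappa\,(1+2t)^{3/2}}\Bigr).
\]
The total is $O(v_e^2/\kappa)$. So the first event in~\eqref{stop} has
probability at most $2\exp(-c\eps^2\kappa)$ for each $e$.

Now fix $x,y$, and let $\Delta$, $I^\pm$ and $\norm{\cdot}_*$ refer to
$\mu_t$. The two kinds of exit multiply $Z(b\pm\delta)/Z(b)$ by
$1+I_e^\pm/\pi_e$ and by $1-I_e^\pm/(1-\pi_e)$. Again the continuous
change compensates the jumps, so both ratios are martingales. Their
product is $1-\Delta$. Therefore the drift of $\Delta$ is
\[
 -(1-\Delta)\sum_eI_e^+I_e^-
   \Bigl(\frac{q_e^1}{\pi_e^2}+\frac{q_e^0}{(1-\pi_e)^2}\Bigr)
 \le\frac{2.1}{1+2t}\cdot\frac{\norm{I^+-I^-}_*^2}{4}
 \le\frac{3\Delta}{1+2t}.
\]
Thus $(1+2t)^{-3/2}\Delta$ is a supermartingale, and it starts at a value
at most $2/\kappa$.

By Lemma~\ref{count}(i) and (iv), the jumps of $\Delta$ are
$O(\Delta^2)$. By Lemma~\ref{corr}, the jump caused by $e$ is also at most
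$\abs{I_e^++I_e^-}+O(\Delta)\abs{I_e^+}$ divided by $\pi_e$ or $1-\pi_e$,
according to the kind of exit. So the quadratic variation of $\Delta$
grows at rate $O(\Delta^3/(1+2t))$. Up to time $\tau$, the martingale part
of our supermartingale therefore has jumps $O(\eps^{-3/2}\kappa^{-2})$ and
quadratic variation $O(\eps^{-3/2}\kappa^{-3})$. It rises by $1/\kappa$
with probability at most $\exp(-c\eps^{3/2}\kappa)$.

Since $\eps^2\kappa\ge C^2\log N$, a union bound over all edges and all
pairs of vertices completes the proof.
\end{proof}

\subsection{Identifying the resistance}\label{s:resist}

\begin{lemma}\label{identify}
For all $T$ and $a$, we have $\E\Eend=(2+O(\ell))\,\En_T(a)$. In
particular,
\[
 \Var(a\cdot X)=(1+O(\ell))\,\En(a),\qquad k_{xy}=(1+O(\ell))/R_{xy}.
\]
\end{lemma}

\begin{proof}
By \eqref{crude} and~\eqref{conserve}, we need only a lower bound on
$\E\En_0$. Let $\mathcal S$ be the event that
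$\sum_{f\in U}(\nabla g)_f^2\ge\frac12\norm{\nabla g}^2$ for all $g$. We
claim that
\begin{equation}\label{sparsify}
 \Prob(\mathcal S^c\mid e\in U)\le N^{-2}\qquad\text{whenever $v_e>0$}.
\end{equation}
Given $X_e=1$ and $X'_e=0$, the two samples are independent and have Gibbs
measures as their laws. By Lemmas~\ref{count}(i) and~\ref{corr}, these
have parameter at least $\kappa-2$ and edge probabilities
$p_f+O(v_f/\kappa)$ for $f\ne e$. Apply Lemma~\ref{coupling} to each of
them with $\eps=\frac1{100}$, which is permitted after increasing $C_0$.
Except with probability $2e^{-c\kappa}$, the set $U$ then contains a
random set that includes each edge $f$ independently with probability
$v_f$.

The matrix Chernoff bound~\cite[Theorem~1.1]{Tropp} concerns a sum, with
mean $I$, of independent positive semidefinite matrices of order at most
$N$ and norm at most $\rho$. It implies that the sum has an eigenvalue
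below $\frac12$ with probability at most $Ne^{-1/(8\rho)}$. Apply it to
the forms $(\nabla g)_f^2$, relative to $\norm{\nabla g}^2$.
By~\eqref{half} we can take $\rho=2/\kappa$, and \eqref{sparsify} follows.

Assume as before that $\norm a^2=\En_T(a)$. Let $g_1,g_2,\ldots$ be a
basis of the functions vanishing on $T$ that is orthonormal for
$\norm{\nabla g}$, and put $Y_i=\sum_{e\in U}a_e(\nabla g_i)_e$. On
$\mathcal S$, completing the square gives
\[ \En_0\ge\sum_{e\in U}a_e^2-2\sum_iY_i^2 . \]
Minimality of $a$ gives $\E Y_i=0$. By~\eqref{half} we have
$\Sigma\preceq2\operatorname{diag}(v)$. So \eqref{covU} and the Schur
product theorem show that the indicators of $U$ have covariance matrix at
most $6\operatorname{diag}(v)$. Since $\sum_i(\nabla g_i)_e^2\le R$, we
get $\E\sum_iY_i^2\le6R\norm a^2$. Together with~\eqref{sparsify}, this
yields
\[ \E\En_0\ge(2-2N^{-2}-12R)\norm a^2=(2-O(\ell))\,\En_T(a). \]
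The two special cases follow from \eqref{cases} and
Lemma~\ref{count}(iv).
\end{proof}

\subsection{Completing the proof}\label{s:finish}

We now drop~\eqref{assume}. Let $\mu$ have positive weights and satisfy
$R\log N\le c$. We will prove that $\kappa\ge1/(2R)$ by deforming $\mu$
into a measure for which this is easy.

Choose $\omega^0$ in the support of $\mu$. For each edge $e$, add a
parallel copy, with its ends interchanged if $\omega_e^0=0$. Also add $N$
edges in each direction between every two vertices. The new multigraph has
at most $N^3$ edges, and its all-ones vector satisfies $\partial\one=2b$.
Extend $p$ by zero on the new edges, and for $0\le t\le1$ put
\[ p(t)=(1-t)\,p+\tfrac t2\one . \]
Then $\partial p(t)=b$. Every coordinate moves towards $\frac12$, so the
resistances for $p(t)$ are at most $R$.

Let $\mu^t$ be the distribution of maximum entropy, on 0-1 vectors with
$\partial\omega=b$, that has mean $p(t)$. A Gibbs measure uniquely
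maximises entropy among the distributions with its mean. So $\mu^0=\mu$,
and for $t>0$ the law $\mu^t$ is the Gibbs measure of the fractional
solution $p(t)$, as recalled before Theorem~\ref{maxent}. The maximum
entropy is a concave and upper semicontinuous function of $t\in[0,1]$, and
is therefore continuous. By compactness and uniqueness, $\mu^t$ is
continuous in $t$. By Lemma~\ref{count}(ii), so is $\kappa(\mu^t)$.

The symmetry $\omega\mapsto\one-\omega$ shows that $\mu^1$ is uniform, and
that for unit weights $Z(b+\delta)=Z(b-\delta)$. For
$\delta=\one_y-\one_x$, the last $2N$ edges added between $x$ and $y$
contribute $j\delta$ to $\partial\omega$ in $\binom{2N}{N+j}$ ways. Fix
the states of all the other edges and use the inequality
\[ \binom{2N}{i+1}+\binom{2N}{i-1}\ge\frac{2N}{N+1}\binom{2N}{i}. \]
It gives $Z(b\pm\delta)\ge\frac N{N+1}Z(b)$, and so
$\Delta_{xy}(\mu^1)\le2/(N+1)$. By Lemma~\ref{count}(ii),
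$\kappa(\mu^1)\ge(N-1)/2\ge1/R$, since the total conductance of the
original network is at most $N/4$.

Suppose that $\kappa(\mu^t)\ge1/(4R)$ for some $t$. If $c$ is small enough
then \eqref{assume} holds for $\mu^t$, with $N^3$ in place of $N$, and
Lemma~\ref{identify} gives $\kappa(\mu^t)\ge1/(2R)$. So the continuous
function $\kappa(\mu^t)$ takes no value in $[1/(4R),1/(2R))$, and it lies
above this interval at $t=1$. Hence $\kappa(\mu)\ge1/(2R)$.

Thus $\mu$ satisfies~\eqref{assume}, with $\ell=O(R\log N)$. Parts (i) and
(ii) of Theorem~\ref{main} follow from Lemmas~\ref{identify}
and~\ref{count}(iv). Part (iii) is Lemma~\ref{coupling}, and part (iv) is
in Lemma~\ref{corr}.

For part (v), put $\psi(x,y)=Z(b+\one_x-\one_y)/Z(b)$. We claim that for
distinct $x,y,z$,
\begin{equation}\label{triangle}
 \psi(x,z)\,\psi(z,y)\le\psi(x,y).
\end{equation}
Let $P$ be a stable polynomial, with partial derivatives denoted by
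subscripts. The ratio $P_x/P$ has nonpositive imaginary part when all
variables are in the upper half-plane. So $\partial_y(P_x/P)\le0$, that is
$PP_{xy}\le P_xP_y$, at real points where $P\ne0$. Start
from~\eqref{poly}, extract the coefficients prescribed by $b$ in the
variables other than $u_x,u_y,u_z$, and set $u_z=1$. Differentiate in
$u_x$ and $u_y$ until the constant term is the one arising from
$Z(b+\one_z-\one_y)$, which is positive by part (ii). The inequality at
the origin is~\eqref{triangle}, as the factorials cancel.

By \eqref{triangle} and part (ii),
\[
 (1-O(R))\,\frac{\psi(x,o)}{\psi(y,o)}\le\psi(x,o)\,\psi(o,y)
 \le\psi(x,y)\le\frac{\psi(x,o)}{\psi(y,o)},
\]
and this also holds when $o\in\{x,y\}$. Hence
$\log\psi(x,y)=h(x)-h(y)+O(R)$. Finally take
$\delta=\one_{e^+}-\one_{e^-}$. Removing $e$ from the graphs that contain
it gives the exact identity
\[ p_e=w_e\,\psi(e^-,e^+)\,(1-p_e-I_e^-). \]
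Since $I_e^-=O(Rv_e)$ by Lemma~\ref{corr}, we have $0<p_e<1$, and part (v)
follows on taking logarithms. This completes the proof of
Theorem~\ref{main}.\qed

\end{document}
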